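# Edge Coloring with $\Delta+O(1)$ Colors in Polylogarithmically Many CONGEST Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized CONGEST algorithm that edge colors every simple $n$-node graph of maximum degree $\Delta$ with $\Delta+O(1)$ colors in $\operatorname{poly}\log n$ rounds. The additive constant is absolute, and the round bound does not depend on $\Delta$. For large degrees, earlier polylogarithmic CONGEST algorithms use $(1+\varepsilon)\Delta$ colors, and coming within a constant of Vizing's bound took $\operatorname{poly}(\Delta,\log n)$ rounds. Even in the LOCAL model, the smallest published palette for polylogarithmic time has size $\Delta+\tilde O(\sqrt\Delta)$.

Along the way, we show how to orient any graph in $\operatorname{poly}\log n$ CONGEST rounds so that indegree and outdegree differ by at most $3$ at every node.

The coloring algorithm finds dense bipartite expanders in the input. It then decides, for each color and vertex, which expander or leftover edge will supply that color. These decisions are almost exactly balanced between the two sides of each expander. Short augmenting paths then complete the color classes.

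## 1 Introduction

An edge coloring partitions the edges of a graph into matchings, one for each color. A graph of maximum degree $\Delta$ needs at least $\Delta$ colors, and by Vizing's theorem [Viz64], $\Delta+1$ colors suffice if the graph is simple. We ask how close a network can get to this bound quickly and with short messages.

In the CONGEST model, the input graph is the network. Its $n$ nodes have unique $O(\log n)$-bit identifiers and know $n$ and $\Delta$. In one round, they can exchange $O(\log n)$ bits along each edge. Removing the limit on the message size gives the LOCAL model.

**Fast algorithms with many spare colors.** Randomized CONGEST algorithms find a $(1+\varepsilon)\Delta$-edge coloring in $\operatorname{poly}\log\log n$ rounds, for constant $\varepsilon$ and large enough $\Delta$ [HN21, HMN22]. Blikstad ⓡ Maus ⓡ de Vos [BMV26], whose paper is our starting point, obtained $(1+\varepsilon)\Delta+O(\sqrt{\log n})$ colors deterministically in $\tilde O(\log^{2.5}n+\log^2\Delta\log n)$ rounds. In LOCAL, polylogarithmic time suffices for $\Delta+\tilde O(\sqrt\Delta)$ colors [CHLPU18]. The term $\sqrt\Delta$ is the size of the fluctuations that independent random choices create at a vertex.

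**Few spare colors at a cost polynomial in $\Delta$.** Bernshteyn [Ber22] reached $\Delta+1$ colors in $\operatorname{poly}(\Delta,\log n)$ LOCAL rounds. Brandt, Narayanan, and Nolin [BNN26] recently did the same in CONGEST. These algorithms extend a partial coloring by recoloring around an uncolored edge. For arbitrary partial colorings, this cannot be fast when $\Delta$ is large: with $\Delta+c$ colors, one extension may require recoloring at distance $\Omega(\frac{\Delta}{c}\log\frac{cn}{\Delta})$ [CHLPU18]. The two lines of work leave the following question open.

> *Can a CONGEST algorithm come within an additive constant of Vizing's bound in polylogarithmic time, for every maximum degree?*

### 1.1 Our Contributions

**Contribution 1: Vizing's bound up to an additive constant.** We show that the answer is yes.

**Theorem 1.1.** *There is an absolute constant $c_0$ and a randomized CONGEST algorithm that, with high probability, edge colors any simple $n$-node graph of maximum degree $\Delta$ with $\Delta+c_0$ colors in $\operatorname{poly}\log n$ rounds.*

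The number of spare colors needed for polylogarithmic time in CONGEST thus drops from $\varepsilon\Delta$ to $O(1)$. We have not optimized $c_0$ or the exponent of the logarithm, and both are large.

Unlike the algorithm of [BMV26], ours is randomized. In LOCAL it can be derandomized by [GHK18, RG20]. Whether it can be derandomized in CONGEST, and whether $c_0=1$ is possible there, remain open.

**Contribution 2: Degree splitting with constant discrepancy.** The splitting routine in [BMV26], based on [GHKMSU20], has discrepancy $\eta\deg(v)+O(1)$ and takes $\tilde O(\eta^{-1}\log n)$ rounds. With that routine, constant discrepancy costs time linear in $\Delta$. Randomization lets us avoid this cost.

**Theorem 1.2.** *With high probability, in $\operatorname{poly}\log n$ CONGEST rounds one can orient any graph so that indegree and outdegree differ by at most $3$ at every node. In the same time, one can color the edges red and blue so that the red and blue degrees differ by at most $6$ at every node.*

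**Outline.** Section 2 explains the approach and collects tools. Section 3 proves Theorem 1.2 in a stronger form. Section 4 uses it to plan the color classes, and Section 5 completes them and proves Theorem 1.1. Appendix A discusses further related work and the origins of our techniques. Appendix B proves a decomposition lemma.

## 2 Background and Technical Overview

### 2.1 The Obstacle

This subsection and the next are informal. Consider a long cycle of groups of $\Delta/2$ vertices, with consecutive groups completely joined. A nearly perfect matching must use almost exactly $\Delta/2$ edges in any two consecutive gaps. If edges are picked independently, these counts are off by about $\sqrt\Delta$. Each color then misses a $1/\sqrt\Delta$ fraction of the vertices, whereas we can afford only an $O(1/\Delta)$ fraction. In a general graph, the groups whose counts matter are also hidden.

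### 2.2 Clusters, Patterns, and Charges

We expose these groups by extracting edge-disjoint bipartite expanders, called *clusters*. Each has average degree $\Omega(\Delta)$, and hence $\Omega(\Delta)$ vertices. The remaining *loose* edges form a graph of small degeneracy.

A *pattern* is a plan for one color. It matches some vertices along loose edges and assigns every other vertex to a cluster containing it. Its *charge* in a cluster is the difference between the numbers of assigned vertices on the two sides. We will show that a pseudorandom pattern extends to a matching that misses only as many vertices as the charges force. An average charge of $O(1)$ per $\Delta$ vertices therefore costs each vertex $O(1)$ colors.

**Challenge 1: Keeping the charges small.** We compute patterns by repeated halving, and each halving must preserve the charges almost exactly. We reduce this to an orientation problem. Most of that problem can be solved without any error inside expanders, and the rest has polylogarithmic degree.

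**Challenge 2: Halving down to degree one.** A vertex can take only one edge per color, so no error at all is allowed at vertices. We pair up the choices at each vertex and alternate along the resulting trails. Degeneracy lets us choose the pairs so that all trails are short, even in the last halvings.

**Challenge 3: Completing a color exactly.** We first match all assigned vertices outside a small random set, using that set as slack. We then match the rest of the small set using reserved random edges, which form an expander on it.

### 2.3 Conventions and Tools

Let $\ell=\lceil\log_2 n\rceil$. We may assume that $n$ is large, since the nodes can use an upper bound in its place. "With high probability" (w.h.p.) means with probability $1-n^{-b}$ for an arbitrarily large constant $b$. We use polynomially many such events and leave the union bounds implicit. *Efficiently* means w.h.p. in $\operatorname{poly}\log n$ CONGEST rounds.

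We often work on virtual graphs of polynomial size, whose nodes are hosted by vertices and whose edges are walks in the network. A family of such graphs is *simulable* if the walks have polylogarithmic length and use each network edge polylogarithmically often in total. Efficient algorithms can be run on all members of a simulable family at once.

We write $\Gamma(S)$ for the neighborhood of $S$ and $\operatorname{vol}(S)$ for its degree sum. A graph is a *$\phi$-expander* if every cut satisfies $e(S,\bar S)\ge\phi\min\{\operatorname{vol}(S),\operatorname{vol}(\bar S)\}$. Such a graph has diameter $O(\ell/\phi)$. By Cheeger's inequality, the second eigenvalue of its normalized adjacency matrix is at most $1-\phi^2/2$. Matrix norms are spectral norms.

We use four known results.

**Fact 2.1** ([CS20]). *For some $\psi=1/\operatorname{poly}\log n$, one can efficiently remove at most $1/100$ of the edges of a graph so that every remaining component is a $\psi$-expander.*

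An integral blocking flow in an $h$-layer acyclic network can be found w.h.p. in $\operatorname{poly}(h,\log n)$ rounds [HHS23], building on [LPP08]. Running $O(h)$ phases of Dinitz's algorithm, with private sources and sinks attached to the nodes, gives the following.

**Fact 2.2.** *Let $h\le\operatorname{poly}\log n$. Consider a directed graph with polylogarithmic integer capacities and polynomially bounded integer supplies and demands. One can efficiently find an integral flow that leaves no residual path of length at most $h$ from remaining supply to remaining demand.*

**Fact 2.3** (Matrix Bernstein inequality [Tro12]). *Let $Y_i$ be independent, symmetric, mean-zero matrices of polynomial dimension, with $\|Y_i\|\le\rho$ and $\|\sum_i\mathbb E Y_i^2\|\le\nu$. Then w.h.p. $\|\sum_iY_i\|=O(\sqrt{\nu\ell}+\rho\ell)$.*

**Fact 2.4** ([BNN26]). *A $(\Delta+1)$-edge coloring of a simple graph can be computed deterministically in $\operatorname{poly}(\Delta,\log n)$ CONGEST rounds.*

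**Lemma 2.5.** *Let $h\le\operatorname{poly}\log n$. Any matching in a bipartite graph can be augmented efficiently until no augmenting path of length at most $h$ remains. If $|\Gamma(S)|\ge(1+\alpha)|S|$ for all subsets $S$ of one side, where $\alpha\ge1/\operatorname{poly}\log n$, then it can be augmented efficiently to cover that side.*

*Proof.* The first claim is Fact 2.2 in the usual residual graph. For the second, grow alternating paths from an uncovered vertex of that side. Until an augmenting path appears, the reached set grows by a factor $1+\alpha$ every two steps. So $h=O(\ell/\alpha)$ suffices. ∎

**Lemma 2.6.** *Sample each edge of a $\phi$-expander of minimum degree $d$ independently with probability $s\ge\ell^2/(\phi^2d)$. W.h.p. the sample is a spanning $\phi/4$-expander in which each $v$ has degree at most $2s\deg(v)$.*

*Proof.* The degree bound follows from Chernoff's inequality. Let $\mathbf D$ be the degree matrix, $L_e$ the Laplacian of edge $e$, and $I_e$ the indicator that $e$ is sampled. Apply Fact 2.3 to $\sum_e(I_e/s-1)\mathbf D^{-1/2}L_e\mathbf D^{-1/2}$, with $\rho,\nu=O(1/(sd))$. The norm of this sum is $o(\phi)$. Evaluating the quadratic form at $\mathbf D^{1/2}\mathbf 1_S$ shows that every $S$ with at most half the volume keeps at least $s\phi\operatorname{vol}(S)/2$ cut edges. ∎

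The last tool is proved in Appendix B.

**Lemma 2.7.** *There is $\phi_0=1/\operatorname{poly}\log n$ with the following property. Given a simple graph and $t\ge1$, one can efficiently compute edge-disjoint bipartite subgraphs, called clusters, and assign each node to one of $O(\ell)$ ordered layers, so that:*

1. *every cluster $C$ is a $\phi_0$-expander with minimum degree at least $\phi_0t$ and at least $t|V(C)|/200$ edges;*
2. *every node lies in $O(\ell)$ clusters;*
3. *every node has at most $t$ non-cluster edges to its own or higher layers.*

## 3 Degree Splitting with Constant Discrepancy

This section proves Theorem 1.2. We first orient most edges without error and then deal with the remainder.

### 3.1 Removing Eulerian Pieces

**Lemma 3.1.** *There is an absolute constant $a$ for which the edges of any multigraph can be partitioned efficiently into:*

- *connected pieces of polylogarithmic diameter, each with an Eulerian orientation; and*
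- *paths of length at most $\ell^a$, with at most $\ell^a$ path ends at each node.*

*Proof.* Loops and pairs of parallel edges are Eulerian pieces. After removing them, the graph is simple. Apply Lemma 2.7 with $t=4\ell^2/\phi_0^4$.

Each node pairs up its non-cluster edges to lower layers into paths of length two, leaving at most one unpaired. Every other non-cluster edge is a path by itself. This creates at most $t+1$ path ends per node.

In each cluster, sample edges with probability $\phi_0/4$ and build a BFS tree of the sample. By Lemma 2.6, the tree is spanning and has depth $O(\ell/\phi_0)$. Place a token at each node of odd degree in the cluster. Going up the tree, each node pairs the tokens it holds and passes at most one to its parent. This joins the odd nodes by edge-disjoint tree paths, which we remove. Over all clusters, each node gets $O(\ell)$ further path ends.

Each node loses at most a $\phi_0/2$ fraction of its edges in the cluster. What remains is therefore a $\phi_0/2$-expander with even degrees. Orient it arbitrarily and give the arcs unit capacity. Treat half of outdegree minus indegree as supply if it is positive, and its absolute value as demand otherwise. Sending flow along an arc reverses that arc. Apply Fact 2.2 with $h=O(\ell/\phi_0)$.

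Suppose that some node still has supply, and grow a directed ball $S$ from it. As long as $S$ contains no demand, at least half of its cut edges point outward. One more step then adds volume at least $(\phi_0/4)\min\{\operatorname{vol}(S),\operatorname{vol}(\bar S)\}$. The ball thus reaches a demand within $O(\ell/\phi_0)$ steps, a contradiction. Hence the final orientation is Eulerian. ∎

### 3.2 Balancing Teams of Nodes

In Section 4 we will need to balance sets of nodes, and we will need some randomness in the output. The next lemma provides both.

**Lemma 3.2.** *Let $g,L\le\operatorname{poly}\log n$ be positive integers. Suppose that the edges of a multigraph are partitioned into $g$ groups and its nodes into teams. Suppose also that each team is connected by a communication tree of polylogarithmic depth, and that the graph and these trees are jointly simulable. Then one can efficiently orient the edges and partition them into bundles so that:*

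1. *all bundles can efficiently toss independent coins, each known throughout its bundle;*
2. *every bundle lies within one group or has $O(L\ell^{a+1})$ edges;*
3. *after reversing any set of bundles, the total indegree and total outdegree of each team $T$ differ by at most $3+|T|g\ell^a/L$.*

*Proof.* Apply Lemma 3.1 to each group. Each Eulerian piece is a bundle. A team $T$ holds at most $|T|g\ell^a$ path ends.

Send these ends up the team's tree. Each tree node packs the ends it holds into *packets* of exactly $2L$ and forwards the rest. The root forms one last, possibly smaller, packet. Pair the ends within each packet, and call each pair a *junction*. At most one end per team stays unpaired. The junctions link the paths into open or closed chains, which may be long.

We cut the chains into short segments while opening at most one junction per packet. Mark each junction with probability $1/(4L)$. Suppose a marked junction has no other mark within $2L$ steps along its chain, and it is the middle of $2L+1$ distinct consecutive junctions. Call these junctions a *window*. Windows are disjoint, and w.h.p. every stretch of $\Theta(L\ell)$ consecutive junctions contains one.

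A packet has at most $L$ junctions, so any $j$ windows meet at least $2j$ packets. The incidence graph of windows and packets is simulable. By Lemma 2.5, we can match every window to a distinct packet that it meets. Each window opens one junction in its packet.

Every resulting segment, including every uncut chain, consists of $O(L\ell)$ paths. Orient it consistently and make it a bundle. Only opened junctions and the unpaired end affect a team's balance. The imbalance is therefore at most one plus twice the number of packets, and there are at most $1+|T|g\ell^a/(2L)$ packets. ∎

*Proof of Theorem 1.2.* For the orientation, use singleton teams, $g=1$, and $L>\ell^a$.

For the red–blue coloring, give each node a left and a right copy. Attach every edge to the left copy of one endpoint and the right copy of the other. Orient this graph, and color an edge red if it points from left to right. Each copy contributes at most $3$ to the discrepancy. ∎

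## 4 Computing Patterns

In this section, $G$ is simple and $\Delta$-regular. Fix $\varepsilon=1/200$ and apply Lemma 2.7 with $t=\varepsilon\Delta$. From now on, "cluster" and "layer" refer to this decomposition. Edges in no cluster are *loose*.

Put $\phi=\varepsilon\phi_0$ and $\delta=\varepsilon/400$. For a cluster $C$, let $A_C,B_C$ be its sides and $|C|$ its number of vertices. Put $\mu_C=|C|/\Delta$. When $C$ is clear from context, write $p_v=\deg_C(v)/\Delta$. Then $C$ is a $\phi$-expander, and

$$p_v\ge\phi,\qquad |E(C)|\ge2\delta\Delta|C|,\qquad \mu_C\ge4\delta. \tag{1}$$

The last inequality follows from the second because $G$ is simple.

**Definition 4.1** (Port system). A *port system of degree $m$* gives every vertex $m$ ports. A port at $v$ is one of the following:

- one end of a copy of a loose edge at $v$, in which case the other end is also in the system;
- a *$C$-port*, for some cluster $C$ containing $v$;
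- a *dummy*.

The *charge* $q_C$ is the number of $C$-ports in $A_C$ minus the number in $B_C$. A *pattern* is a port system of degree one without dummies. For a pattern, $U(C)$ denotes the set of vertices that have a $C$-port.

We write $+$ for the disjoint union of port systems. A *split* of $P$ is a partition $P=P_1+P_2$ into two port systems of equal degree.

**The pool.** The initial *pool* is a port system of degree $\Delta$. It contains every loose edge once and $\deg_C(v)$ many $C$-ports at each $v\in V(C)$. All its charges are zero.

We remove patterns from the pool in *batches*, according to a fixed schedule with a parameter $D$ that is a power of two. While the pool has degree $K\ge D^2$, the next batch removes $k$ patterns. Here $k$ is the largest power of two that divides $K$ and is at most $K/D$.

At first, $k$ runs through increasing powers of two. Once it is limited by $K/D$, it stays above $K/(2D)$. There are therefore $O(D\ell)$ batches. Those with $k<D$ come first, and together they contain fewer than $D$ patterns.

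**Definition 4.2** (Test). An *$M$-test* for $C$ is a family $(Z_v)_{v\in V(C)}$ of positive semidefinite matrices, of one polynomial dimension, with $\|Z_v\|\le1/M$ and $\|\sum_vp_vZ_v\|\le2$. Scalars count as matrices.

Our goal in this section is the following theorem.

**Theorem 4.3.** *For every $\eta=1/\operatorname{poly}\log n$, there is a power of four $M\le\operatorname{poly}\log n$, with $M\ge\ell^3/(\eta\phi)^2$, such that the following holds for $D=M^2$ and $\Delta\ge D^2$. All batches can be computed efficiently, and w.h.p.:*

1. *Whenever the pool has degree $K$, each $v\in V(C)$ has $(1\pm\eta/4)p_vK$ many $C$-ports in it.*
2. *Every pattern has $|q_C|=O(\ell\mu_C)$, and the sum of $|q_C|$ over all patterns is $O(|C|)$. The hidden constants are absolute.*
3. *For any pattern of a batch, and any $M$-test chosen independently of the random bits of that batch,*
$$\Big\|\sum_{v\in U(C)}Z_v-\sum_{v\in V(C)}p_vZ_v\Big\|\le\eta.$$

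### 4.1 Splitting along Short Trails

Suppose the ports at each vertex have been paired. Link the two ports of each pair, and link the two ends of each edge copy. We call the resulting components *trails*. A trail is either closed, or it has two terminal ports, each a cluster port or a dummy.

A pairing is *good* if all trails have polylogarithmic length and every closed trail has an even number of pairs. Each trail of a good pairing can be divided between $P_1$ and $P_2$ in exactly two ways that separate all pairs and keep all edge copies whole.

For weights $Z_\pi$ on the ports, let $Z(P)$ be their sum over $P$.

**Lemma 4.4.** *For every $\xi=1/\operatorname{poly}\log n$, there is $M_0\le\operatorname{poly}\log n$, independent of the trail lengths, with the following property. Given a port system $P$ of degree $m$ and a good pairing, one can efficiently compute a split $P=P_1+P_2$ that separates all pairs and satisfies:*

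1. *Every port goes to $P_1$ with probability $1/2$.*
2. *Every cluster $C$ has $|q_C(P_1)-q_C(P_2)|\le9+m\mu_C/\ell$.*
3. *Fix positive semidefinite weights with $\|Z_\pi\|\le\rho$, at most two of which are nonzero on any trail. Then w.h.p. $\|Z(P_1)-Z(P_2)\|\le\xi\|Z(P)\|+M_0\rho$.*

*This can be done simultaneously for any family of systems whose degrees sum to at most $4\Delta$ and which contain $O(\ell)$ copies of each loose edge in total.*

*Proof.* **Reduction to an orientation.** Let $\chi(\pi)=1$ for $\pi\in P_1$ and $\chi(\pi)=-1$ otherwise. For a terminal port, put $y(\pi)=-\chi(\pi)$ if it is a $C$-port in $B_C$, and $y(\pi)=\chi(\pi)$ otherwise. Then $q_C(P_1)-q_C(P_2)$ is the sum of $y$ over the $C$-ports.

For an open trail with terminals $\pi,\pi'$, the product $y(\pi)y(\pi')$ is the same in both ways of dividing it. If the product is $-1$, give both terminals type $0$. Otherwise give one type $1$ and the other type $2$. Put $z=y$ on types $0$ and $1$, and $z=-y$ on type $2$.

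Now $z(\pi)=-z(\pi')$ on every open trail. Dividing the trail is thus the same as orienting it away from its terminal with $z=1$. It suffices to balance $z$ for each cluster and type.

**Building the virtual graph.** Each vertex becomes a *center* for $P$ with probability $\min\{1,m\ell^2/(\phi\Delta)\}$. W.h.p. a cluster $C$ has at most $2m\mu_C\ell^2/\phi$ centers, and each of its vertices has at least $\min\{m,\phi\Delta\}$ centers among its neighbors in $C$.

Each vertex distributes its $C$-ports evenly over these centers, sending $O(1/\phi)$ ports along each edge. A center hosts one virtual node per cluster and type, and each dummy gets a private node. Open trails become edges between these nodes.

The nodes belonging to one cluster and type form a team, and each dummy node forms its own team. To connect the teams of $C$, sample its edges with probability $\ell^2/(\phi^3\Delta)$ and take a BFS tree, using Lemma 2.6.

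Over the whole family, each vertex is a center $O(\ell^2/\phi)$ times, and each edge is sampled $O(\ell^2/\phi^3)$ times. All these graphs and trees are therefore jointly simulable.

**Choosing the split.** Put each open trail into one of $g=\lceil\ell^2/\xi^2\rceil$ groups, uniformly at random. Apply Lemma 3.2 with $L=\lceil6g\ell^{a+3}/\phi\rceil$. Regard each closed trail as a further bundle. Reverse every bundle independently with probability $1/2$. This gives (1). Summing the imbalances of the three teams of $C$ gives (2).

For (3), put $s=\|Z(P)\|$. By Fact 2.3, the weight of each group has norm at most $2s/g+O(\rho\ell)$. The weight of each bundle therefore has norm at most
$$\beta=2s/g+O(\rho L\ell^{a+1}).$$
Let $Z_b^+$ and $Z_b^-$ be the weights of the two parts of bundle $b$ before its coin is tossed. Then
$$(Z_b^+-Z_b^-)^2\preceq2(Z_b^+)^2+2(Z_b^-)^2\preceq2\beta(Z_b^++Z_b^-).$$
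Applying Fact 2.3 to the coins gives $\|Z(P_1)-Z(P_2)\|=O(\sqrt{\beta s\ell}+\beta\ell)$. This is at most $\xi s+M_0\rho$ for $M_0=L\ell^{a+3}/\xi$. ∎

### 4.2 Finding Good Pairings

An edge port is an *up port* if the other end of its edge lies in the same or a higher layer. All other ports, including cluster ports and dummies, are *down ports*. The next two lemmas hold for any assignment of the vertices to $\Lambda\le\operatorname{poly}\log n$ layers.

**Lemma 4.5** (Simple pairing). *Suppose that $m$ is even and each vertex has at most $m/2$ up ports. Pair every up port with a down port, and pair the remaining ports arbitrarily. This pairing is good, and each trail contains at most two up ports of any one vertex.*

*Proof.* When a trail leaves a vertex through a down port, it either ends or enters a lower layer through an up port. In the second case, it leaves through a down port again. Every trail thus consists of an ascent followed by a descent, possibly joined by one edge within a layer. ∎

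To use this pairing at degree two, we must first reduce the number of up ports to at most one everywhere. Concentration bounds are too weak for this, so we use another pairing.

**Lemma 4.6.** *Let $P$ have degree $m\le\operatorname{poly}\log n$ divisible by four, no dummies, and no edge within a layer. Suppose each vertex has at most $u\ge1$ up ports, where $m\ge19u+8$. Then one can efficiently find good pairings for two successive splits, after which each vertex has at most $\lfloor(u+1)/4\rfloor+1$ up ports.*

*Proof.* **Private ports.** Each vertex chooses nine *private* down ports, so that no vertex is the lower endpoint of more than one private edge port. A vertex with at least nine cluster ports chooses nine of those.

Every other vertex has at least $m-u-8\ge18u$ edge ports leading down. Any $j$ such vertices therefore have at least $18j$ lower neighbors. Lemma 2.5, applied to nine clones of each of these vertices, finds their private ports.

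In the first split, three private ports at each vertex serve as *lanes*. The other six form three *protected pairs*. Exactly three of those six survive, and they are the lanes of the second split. The second split has no protected pairs.

**The pairing.** In each split, a vertex proceeds as follows.

1. If one of its up ports is the lower end of a lane, it pairs that port with its first lane.
2. It pairs its other up ports among themselves. If one remains, it pairs that port with its second lane.
3. It pairs all still unpaired ports uniformly at random. These are down ports, and they include its third lane.

A split leaves at most $\lfloor u/2\rfloor+1$ up ports if step 1 applies, and at most $\lceil u/2\rceil$ otherwise. At each vertex, step 1 applies in at most one of the two splits. Composing the bounds in either order gives at most $\lfloor(u+1)/4\rfloor+1$.

**The trails.** A trail that leaves a vertex through a lane keeps descending through lanes, and it ends within $\Lambda$ steps. So lanes occur only near the two ends of an open trail, and never on a closed one. Away from lanes, pairs of up ports alternate with pairs of down ports. In particular, closed trails have an even number of pairs.

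Two consecutive pairs of down ports cannot both be protected, since the vertex between them would be the lower endpoint of two private ports. Hence any four consecutive pairs away from lanes include one from step 3.

Follow a trail from any port until it meets a lane or finishes. Reveal the random pairing of a vertex only when it is first needed. Each such revelation leads into a lane with probability at least $1/m$. W.h.p. there are $O(m\ell)$ revelations, and each revealed vertex contributes at most $m/2$ random pairs. All trails therefore have length $O(m^2\ell+\Lambda)$. ∎

### 4.3 Proof of Theorem 4.3

Take $\xi=\eta/\ell^2$ in Lemma 4.4. Let $M$ be the least power of four that is at least $\ell^2M_0/\eta$ and at least $\ell^3/(\eta\phi)^2$. Along with statement (1), we maintain that at most a $2\varepsilon$ fraction of each vertex's pool ports are up ports.

**The algorithm for one batch.** Steps 1–3 use the simple pairing. Steps 2–4 run in parallel on the $k$ systems produced by Step 1.

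- **Step 1: Branch.** Split the pool $\log_2k$ times, keeping both halves each time. This gives $k$ disjoint systems of degree $m=K/k\ge D$. Let $P^*$ be one of them.
- **Step 2: Reach a power of two.** Let $r$ be a sufficiently large multiple of $\ell$, and let $m_r$ be the power of two in $(m,2m]$. For $i=r-1,\dots,0$, choose $b_i\in\{1,2\}$ so that $m_i=2m_{i+1}-b_im$ lies in $(m,2m]$. Let $P^{(0)}$ consist of $m_0$ dummies per vertex. To obtain $P^{(i+1)}$, add $b_i$ copies of $P^*$ to $P^{(i)}$, split, and keep the first half. Each dummy survives with probability $2^{-r}$, so w.h.p. $P^{(r)}$ has none.
- **Step 3: Halve.** Keep splitting, retaining the first half, until the degree is $M$.
- **Step 4: Finish.** Properly color the vertices with $M+1$ colors with respect to the loose edges of the current system, using the standard $O(\ell)$-round randomized algorithm. Refine each layer by these colors. Apply Lemma 4.6 at degrees $M,M/4,\dots,64$. Then split four more times with the simple pairing.

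The result is a pattern whose ports are copies of ports of $P^*$. We remove those originals from the pool. Throughout the batch, the degrees sum to at most $4\Delta$, and each loose edge has $O(\ell)$ copies. Lemma 4.4 thus applies to all systems simultaneously.

**Tracking averages.** Put weights on the pool's ports. Copies inherit their weight, and dummies have weight zero. Let $\bar Z(P)$ be $Z(P)$ divided by the degree of $P$.

Passing from a system of degree $m'$ to one of its halves changes $\bar Z$ by $\pm(Z(P_1)-Z(P_2))/m'$. Adding $b_i$ copies of $P^*$ in Step 2 multiplies the difference from $\bar Z(P^*)$ by $m_i/(2m_{i+1})<1$. These factors have product at most $2^{1-r}$. Every system $P$ in the batch therefore satisfies

$$\big\|\bar Z(P)-(1-\theta)\bar Z(\text{pool})\big\|\le\sum\frac{\|Z(P_1)-Z(P_2)\|}{m'}. \tag{2}$$

The sum runs over the $O(\ell)$ splits leading to $P$. The number $\theta\in[0,1]$ does not depend on the weights, and it is at most $2^{1-r}$ after Step 2.

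**The pairings exist.** Give weight one to the up ports of a fixed vertex. By Lemmas 4.4(3) and 4.5, each split in Steps 1–3 contributes at most $\xi+M_0/M\le2\eta/\ell^2$ to (2). Inductively, the fraction of up ports stays at most $3\varepsilon$, so the simple pairing is available.

Refining the layers creates no up ports and leaves no edge within a layer. If $u\le3\varepsilon m'+2$, then
$$\lfloor(u+1)/4\rfloor+1\le3\varepsilon m'/4+2,$$
so this bound persists through Step 4. For $m'\ge256$, it implies $m'\ge19u+8$. For $m'=64$, it gives $u\le2$, so Lemma 4.6 applies again and leaves at most one up port per vertex. The last four simple pairings are therefore available too.

**Statement (1).** Take expectations in the calculation behind (2), using Lemma 4.4(1). Each pool port is removed with probability $k/K$, up to a polynomially small error caused by $\theta$ and the failure events.

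Consider the fraction of a vertex's pool ports that are $C$-ports, or that are up ports, and stop the process at the first failure. Up to that negligible error, this fraction is a martingale over the $O(D\ell)$ batches. Its increments are at most $k/(K-k)\le2/D$. By Azuma's inequality, w.h.p. it moves by $O(\ell/\sqrt D)=o(\eta\phi)$. This proves (1) and the invariant on up ports.

**Statement (3).** Give weight $Z_v$ to each $C$-port of $v$. A trail has at most two cluster ports, so Lemma 4.4(3) applies in every step. By (1), $\bar Z(\text{pool})$ is within $\eta/2$ of $\sum_vp_vZ_v$.

As long as $\|\bar Z\|\le3$, a split contributes at most $3\xi+M_0/M\le4\eta/\ell^2$ to (2). The total is $o(\eta)$, which also preserves the condition $\|\bar Z\|\le3$. This proves (3).

**Statement (2).** Apply (2) to the charge, using Lemma 4.4(2). The right side is at most $\sum(9/m'+\mu_C/\ell)$. The degrees are at least $M$ in Steps 1–3 and decrease geometrically in Step 4. The sum is therefore $O(1+\mu_C)$, which is $O(\mu_C)$ since $\mu_C\ge4\delta$.

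Every pattern thus has charge $\bar q_C(\text{pool})\pm O(\mu_C)$. Removing $k$ patterns changes $\bar q_C(\text{pool})$ by $O(\mu_Ck/K)$. This quantity starts at zero, so its absolute value is $O(\mu_C\ln(\Delta/K))$ when the pool has degree $K$. This gives the bound for a single pattern. The total over all patterns is at most
$$O(\mu_C)\sum_{\text{batches}}k\Big(1+\ln\frac\Delta K\Big)\le O(\mu_C)\int_0^\Delta\Big(1+\ln\frac\Delta x\Big)\,dx=O(|C|).\qquad∎$$

## 5 From Patterns to a CONGEST Edge Coloring

This section proves Theorem 1.1. We keep the setting of Section 4 and put
$$\gamma=\phi^6/\ell^2,\qquad\eta=\gamma^3.$$
Let $M$ and $D=M^2$ be given by Theorem 4.3, and assume $\Delta\ge D^2$. Let $K_{\rm end}<D^2$ be the final degree of the pool.

### 5.1 The Algorithm

Batches with $k<D$ are *idle*, and we discard their patterns. Every other pattern gets a color of its own. At the start, each cluster edge independently reserves itself for at most one non-idle batch. It picks a given batch of size $k$ with probability $k/(2\Delta)$.

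Consider a non-idle batch of size $k$ that starts with pool degree $K$. Let $J$ consist of the uncolored cluster edges that are not reserved for this or a later batch. We make the following fresh random choices.

- For each color $c$ of the batch, each vertex joins $V_c$ with probability $\gamma$. Each member of $V_c$ joins $V'_c$ with probability $\gamma$.
- Each vertex joins at most one of the sets $O_c$, each with probability $D/K\le1/k$.
- Each edge of $J$ picks a uniformly random color of the batch. The edges that pick $c$ form $J_c$.
- Each edge reserved for this batch picks a uniformly random color $c$ among those for which both its endpoints lie in $V_c$. The edges that pick $c$ form $R_c$.

Since $k\ge D$, w.h.p. every edge has $(1\pm\eta)\gamma^2k$ options in the last step. It finds one by trying $O(\ell/\gamma^2)$ random colors. The procedure that computes the patterns uses separate random bits and never reads these choices, the reservations, or the coloring.

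Fix a color $c$ and a cluster $C$ with sides $A,B$. Let $U=U(C)$ come from the pattern of $c$, and put $W=U\cap V_c$ and $W'=U\cap V'_c$. We give color $c$ to the loose edges of the pattern. Inside $C$, we proceed as follows.

- **Step 1: Balance.** Remove $|q_C|$ vertices, called *holes*, from the larger side of $U$. Choose them in $O_c\setminus V_c$.
- **Step 2: Cover.** Let $X$ be $U\setminus W$ without the holes. Find a matching in $J_c\cap E(C)$ that covers $X$ and stays within $X\cup W'$.
- **Step 3: Absorb.** Find a perfect matching in $R_c\cap E(C)$ on the still unmatched vertices of $W$.

Both matchings get color $c$. Each vertex has only one port in the pattern, so the whole color class is a matching. It covers every vertex that is not a hole.

The graphs $J_c$ and $R_c$ are edge-disjoint, and their edges only need information about their own color. Steps 2 and 3 can therefore run for all colors and clusters at once. We show by induction over the batches that all three steps succeed.

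### 5.2 Choosing the Holes

**Lemma 5.1.** *Step 1 can be carried out efficiently so that every vertex is a hole $O(1)$ times in the entire algorithm.*

*Proof.* Call $v$ *heavy* in $C$ if $p_v\ge\delta$. A vertex is heavy in at most $1/\delta$ clusters. By (1), the values $p_v$ on either side of $C$ sum to at least $2\delta|C|$. The heavy vertices of that side contribute at least $\delta|C|$.

W.h.p. $V_c$ contains at most $2\gamma|C|$ vertices of $C$. Apply Theorem 4.3(3) with weight $1/|C|$ on the heavy vertices of one side that lie outside $V_c$. It shows that each side of $U$ has at least $\delta|C|/2$ such vertices.

By Theorem 4.3(2), cluster $C$ needs at most $c_1|C|$ holes in total, for an absolute constant $c_1$. Call a vertex *exhausted* once it has been a hole of $C$ exactly $h_0=\lceil4c_1/\delta\rceil$ times. At most $\delta|C|/4$ vertices are ever exhausted. Each side of $U\setminus V_c$ thus has at least $\delta|C|/4$ heavy vertices that are not exhausted.

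The set $O_c$ is independent of these candidates. W.h.p. it contains at least $\delta|C|D/(8K)\ge\delta D\mu_C/8$ of them on each side. This exceeds $|q_C|=O(\ell\mu_C)$.

To select the holes, each color samples $E(C)$ with probability $\ell^2/(\phi^3\Delta)$ and builds its own BFS tree. These trees have polylogarithmic depth and congestion. Counting on the tree determines $q_C$ and selects exactly $|q_C|$ candidates in $O_c$.

A vertex lies in at most one $O_c$ per batch, so it never exceeds the limit $h_0$ in a cluster. It is therefore a hole at most $h_0/\delta$ times. ∎

### 5.3 Covering Most Vertices

**Lemma 5.2.** *Step 2 can be carried out efficiently.*

*Proof.* All degrees and neighborhoods in this proof are taken within $C$. The uncolored degree of $v$ is the sum of three terms: its $C$-ports in the pool, its $C$-ports in discarded patterns, and its earlier holes in $C$. By Theorem 4.3(1) and $K\ge D^2$, this sum is $(1\pm\eta)p_vK$.

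Of these edges, $p_v(K-K_{\rm end})/2\pm O(\sqrt{K\ell})$ are reserved for this or a later batch. With $K'=(K+K_{\rm end})/2$, we obtain
$$\deg_J(v)=(1\pm O(\eta))p_vK'.$$

Condition on everything before this batch. Give each edge $uv\in J_c$ the weight
$$x_{uv}=\frac{k}{K'p_up_v}\le\frac{2}{D\phi^2}\le\frac1M.$$
Let $Q$ be one of $V(G),V_c,V'_c,O_c$. Let $\tau$ be its density, which is $1$, $\gamma$, $\gamma^2$, or $D/K$, respectively. For a fixed $v$, put $Z_u=x_{uv}$ if $uv\in J_c$ and $u\in Q$, and put $Z_u=0$ otherwise. Chernoff's inequality gives
$$\sum_up_uZ_u=\frac{k}{K'p_v}\,|\Gamma_{J_c}(v)\cap Q|=\tau\pm O(\eta).$$
These weights form an $M$-test that is independent of the bits used for this batch's patterns. By Theorem 4.3(3), the edges from $v$ to $U\cap Q$ have total weight $\tau\pm O(\eta)$.

The holes lie in $O_c$, and $D/K\le\eta$. So every vertex sends weight $1-\gamma\pm O(\eta)$ to $X$, and weight $1-\gamma+\gamma^2\pm O(\eta)$ to $X\cup W'$. Let $S$ be a subset of one side of $X$, and count the weight between $S$ and its neighbors in both ways. Since $\eta=\gamma^3$, we get
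$$|\Gamma_{J_c}(S)\cap(X\cup W')|\ge(1+\gamma^2/2)|S|.$$

By Lemma 2.5, we can match $X\cap A$ into $(X\cup W')\cap B$. Set aside the matching edges that end in $W'$. Use Lemma 2.5 again to augment the remaining matching until it matches $X\cap B$ into $(X\cup W')\cap A$. Augmenting never uncovers a vertex. Finally, restore every set-aside edge whose endpoint in $A$ is still uncovered. The result covers $X$. ∎

### 5.4 Absorbing the Rest

Let $Y$ be the set of unmatched vertices of $W$ after Step 2. It satisfies $W\setminus W'\subseteq Y\subseteq W$. Because of Step 1, it has equally many vertices in $A$ and $B$. The next lemma covers all such sets at once. Together with Lemma 2.5, it shows that Step 3 can be carried out efficiently.

**Lemma 5.3.** *W.h.p. the following holds for every $Y$ with $W\setminus W'\subseteq Y\subseteq W$ and $|Y\cap A|=|Y\cap B|$. In the graph that $R_c\cap E(C)$ induces on $Y$, every non-perfect matching has an augmenting path of length $O(\ell/\phi^2)$.*

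*Proof.* The sets $W,W',R_c$ depend on three independent sources of randomness. We reveal first the sets $V_c,V'_c$ for all colors of the batch, then the patterns, and last the reservations and color choices of the edges.

**Restricting the vertices.** Write $d_v=\deg_C(v)$. Let $N$ be the $A\times B$ matrix with entry $1/\sqrt{d_ud_v}$ for each edge $uv$ of $C$. Its singular values satisfy $\sigma_1(N)=1$ and $\sigma_2(N)\le1-\phi^2/2$.

Put $w_v=1/(\gamma p_v)$ for $v\in W$, and $w_v=0$ otherwise. Let $\Omega_A,\Omega_B$ be the diagonal matrices of these weights on the two sides.

For $v\in A$, let $n_v$ be row $v$ of $N$, written as a column vector. Then $\|n_v\|^2\le1/(\phi\Delta)$. Put $Z_v=n_vn_v^{\mathsf T}/(\gamma p_v)$ for $v\in A\cap V_c$, and $Z_v=0$ otherwise. By Fact 2.3, applied to the choice of $V_c$, the sum $\sum_vp_vZ_v$ is within $\eta$ of $N^{\mathsf T}N$. Also $\|Z_v\|\le1/(\gamma\phi^2\Delta)\le1/M$, so this is an $M$-test. Theorem 4.3(3), and the same argument for $B$, give
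$$\|N^{\mathsf T}\Omega_AN-N^{\mathsf T}N\|\le2\eta,\qquad\|N\Omega_BN^{\mathsf T}-NN^{\mathsf T}\|\le2\eta.$$
Put $N'=\Omega_A^{1/2}N\Omega_B^{1/2}$, and let $\lambda_2$ denote the second largest eigenvalue. Since $\|\Omega_B\|\le1/(\gamma\phi)$, Weyl's inequality gives
$$\begin{aligned}\sigma_2(N')^2&\le\lambda_2\big(\Omega_B^{1/2}N^{\mathsf T}N\Omega_B^{1/2}\big)+\frac{2\eta}{\gamma\phi}\\&=\lambda_2\big(N\Omega_BN^{\mathsf T}\big)+\frac{2\eta}{\gamma\phi}\le\sigma_2(N)^2+o(\phi^2).\end{aligned}\tag{3}$$

Next fix $v$. Use the scalar test with weight $1/(\gamma p_ud_v)$ on each $u\in\Gamma_C(v)\cap V_c$, and the same test with $V'_c$ in place of $V_c$. Chernoff's inequality and Theorem 4.3(3) give
$$\sum_{u\in\Gamma_C(v)}\frac{w_u}{d_v}=1\pm O(\eta),\qquad\sum_{u\in\Gamma_C(v)\cap W'}\frac{w_u}{d_v}=O(\gamma).\tag{4}$$
For an edge $uv$ inside $W$, the entry of $N'$ is $1/(\gamma\Delta p_up_v)=w_u/d_v$. So (4) describes the row and column sums of $N'$ on $W$.

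**Sampling the edges.** Each edge of $C$ inside $W$ independently lies in $R_c$ with probability $(1\pm O(\eta))/(2\gamma^2\Delta)$. Let $F$ be the matrix with entry $2\gamma/(p_up_v)$ for each such edge $uv\in R_c$, and zero elsewhere.

Entrywise, $\mathbb EF=(1\pm O(\eta))N'$. The norm of a matrix is at most its largest absolute row or column sum, so (4) gives $\|\mathbb EF-N'\|=O(\eta)$. Apply Fact 2.3 to the symmetric dilation of $F-\mathbb EF$, with $\rho,\nu=O(\gamma/\phi^2)$. This yields
$$\|F-\mathbb EF\|=O(\sqrt{\gamma\ell}/\phi)=o(\phi^2).$$
The same deviation bound holds for each row and column sum of $F$, and for the part of that sum lying in $W'$.

Let $F_Y$ be the submatrix of $F$ on $Y$. It arises by deleting only vertices of $W'$ from $W$, so by (4) all its row and column sums are $1\pm o(\phi^2)$. Passing to a submatrix does not increase singular values. With (3), we conclude that
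$$\sigma_1(F_Y)\le1+o(\phi^2),\qquad\sigma_2(F_Y)\le1-\phi^2/2+o(\phi^2).\tag{5}$$

**Short augmenting paths.** Put $y=|Y\cap A|$. Take a nonempty set $S\subseteq Y\cap A$, and let $T$ be its neighborhood in the graph on $Y$. Suppose $|T|<y$. All row and column sums are positive, so $T$ is nonempty and $|S|<y$.

Compress $F_Y$ to a $2\times2$ matrix, using the normalized indicator vectors of $S$ and $T$ and of their complements in the two sides of $Y$. No edge joins $S$ to the complement of $T$, so this matrix is triangular. Its diagonal entries are at least
$$(1-o(\phi^2))\sqrt{\frac{|S|}{|T|}}\qquad\text{and}\qquad(1-o(\phi^2))\sqrt{\frac{y-|T|}{y-|S|}}.$$
Their product is the determinant, which is at most $\sigma_1(F_Y)\sigma_2(F_Y)$. By (5),
$$\frac{|T|}{y-|T|}\ge\Big(1+\frac{\phi^2}{2}\Big)\frac{|S|}{y-|S|}.$$

Now grow alternating paths from an unmatched vertex of $Y\cap A$, and let $S$ be the reached part of that side. If its neighborhood $T$ has no unmatched vertex, then $|T|<y$, and two more steps reach at least $|T|$ vertices of $A$. The ratio $|S|/(y-|S|)$ then grows by a factor $1+\phi^2/2$. While no unmatched vertex of $B$ is adjacent to $S$, this ratio lies between $1/y$ and $y$. So such a vertex is reached within $O(\ell/\phi^2)$ steps. ∎

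### 5.5 Main Result

*Proof of Theorem 1.1.* **Making the graph regular.** Take two copies of the input graph. For each vertex $v$ of degree $\Delta-j$ with $j>0$, add a private copy of $K_{\Delta,\Delta}$ with a matching of size $j$ removed. Join the $j$ deficient vertices on one side to the first copy of $v$, and those on the other side to the second copy.

The new graph is simple and $\Delta$-regular, and it has $O(n^2)$ vertices. Each vertex simulates its two copies and its gadget, so each network edge carries two edges. It therefore suffices to color regular graphs.

**Number of colors.** If $\Delta<D^2$, we use Fact 2.4 directly. Otherwise we run the algorithm of Section 5.1, which succeeds w.h.p. by Lemmas 5.1–5.3. Let $s$ be the number of colors it uses. This number is fixed by the schedule, and $\Delta-s<D^2+D$.

Every vertex sees each of these colors unless it is a hole for that color. By Lemma 5.1, the uncolored graph has maximum degree at most $\Delta'=\Delta-s+h_0/\delta$. Make it $\Delta'$-regular as above, and color it with $\Delta'+1$ new colors using Fact 2.4. The total is
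$$s+\Delta'+1=\Delta+h_0/\delta+1=\Delta+O(1).$$

**Round complexity.** The clusters are computed once. There are $O(D\ell)=\operatorname{poly}\log n$ batches, and each takes $\operatorname{poly}\log n$ rounds. Since $\Delta'\le\operatorname{poly}\log n$, the final coloring also takes $\operatorname{poly}\log n$ rounds. ∎

## A Further Related Work

**Edge coloring.** Su and Vu [SV19] obtained $\Delta+2$ colors in $\operatorname{poly}(\Delta,\log n)$ randomized LOCAL rounds. The dependence on $n$ in Bernshteyn's algorithm was improved in [Chr23, BD25], and [BBN26] studies $\Delta+1$ colors on bipartite graphs. Any randomized algorithm that uses fewer than $2\Delta-1$ colors needs $\Omega(\log_\Delta\log n)$ rounds [CHLPU18].

**Degree splitting.** Edge coloring by halving along trails goes back to Gabow [Gab76]. Step 2 in Section 4.3 adapts Alon's idea [Alo03] of reaching a power of two with copies and dummy edges that vanish under halving. The short segments in Lemma 3.2 play the role of the path decompositions of [GHKMSU20]; see [MNS26] for faster deterministic splitting. Randomly signing exactly balanced pieces resembles the use of short cycles in degree-preserving sparsification [CGPSSW18].

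**Absorption and expanders.** Covering everything outside a small random set and then finishing inside it is a standard form of the absorption method; see [RRS06, KO13]. Ferber and Jain [FJ20] construct 1-factorizations of strong spectral expanders by a sequential algorithm. The layers in Lemma 2.7 follow the $H$-partition of [BE10]. The trimming in Appendix B is due to Saranurak and Wang [SW19], and its gradually increasing sink capacities are due to Chen, Meierhans, Probst Gutenberg, and Saranurak [CMPS25].

## B Dense Expanders in the CONGEST Model

Fact 2.1 does not bound the minimum degree of its components. We obtain such a bound by trimming, following [SW19, CMPS25], and include the argument for completeness.

**Lemma B.1.** *There is $\kappa=O(\ell/\psi)$ with the following property. Given a $\psi$-expander $X$ and a node set $Q$, one can efficiently delete a superset of $Q$ of volume at most $3\kappa\operatorname{vol}(Q)$. The remaining node set $X'$ satisfies*
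$$e(S,X'\setminus S)\ge\frac\psi4\min\{\operatorname{vol}(S),\operatorname{vol}(X'\setminus S)\}\qquad\text{for all }S\subseteq X'.$$
*All volumes are measured in $X$.*

*Proof.* Let $r$ be a sufficiently large multiple of $\ell$, and give every edge capacity $\kappa=\lceil2r/\psi\rceil$. Delete $Q$. We maintain that every edge from a deleted node to a remaining node delivers $\kappa$ units of flow. The initial unrouted supply is at most $\kappa\operatorname{vol}(Q)$.

Repeat the following $r$ times, where $x$ is the unrouted supply at the start of the iteration. Add $\deg_X(v)$ to the demand of every remaining node $v$, and apply Fact 2.2 to the residual network with $h=4\kappa$.

If supply remains, every node within residual distance $h$ of it has absorbed its new demand. These nodes have total volume at most $x$. Hence one of the distance levels $1,\dots,h$ has volume at most $x/h$. Find such a level by counting on a BFS tree of $X$, and delete all nodes at smaller distance, together with their supply.

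Every edge from a newly deleted node to a remaining node is either saturated in that direction or ends in the chosen level. Raising the flow on these edges to $\kappa$ creates at most $2\kappa x/h=x/2$ new supply.

After $r$ iterations, no supply remains. The deleted volume is at most $(1+2\kappa)\operatorname{vol}(Q)$. Let $S\subseteq X'$ have at most half the volume of $X'$, and let $e_0$ count its edges to deleted nodes. Flow conservation gives
$$\kappa e_0\le r\operatorname{vol}(S)+\kappa\,e(S,X'\setminus S).$$
Combining this with the expansion of $X$, we get
$$\psi\operatorname{vol}(S)\le e_0+e(S,X'\setminus S)\le\frac\psi2\operatorname{vol}(S)+2e(S,X'\setminus S).\qquad∎$$

*Proof of Lemma 2.7.* Let $H_1$ be the input graph. In iteration $i$, all nodes of degree at most $t$ in $H_i$ form layer $i$ and leave with their edges. Let $H'$ be the remaining graph. It has at most $2|E(H_i)|/t$ nodes.

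Choose a uniformly random bipartition of $H'$, and apply Fact 2.1 to the crossing edges. Ignore components $X$ with fewer than $t|V(X)|/100$ edges. Together they contain at most $|E(H_i)|/50$ edges.

In every other component $X$, apply Lemma B.1 to the set $Q$ of nodes with degree below $t/(600\kappa)$. The deleted volume is at most $t|V(X)|/200\le|E(X)|/2$, so at least half of the edges remain. The remaining graph is a $\psi/4$-expander of minimum degree at least $\psi t/(2400\kappa)$. Make it a cluster. This gives property (1) with $\phi_0=\psi/(2400\kappa)$.

Let $H_{i+1}$ be $H'$ without the new cluster edges. Half of the edges of $H'$ cross the bipartition in expectation, so
$$\mathbb E|E(H_{i+1})|\le\tfrac34|E(H')|+\tfrac3{200}|E(H_i)|\le\tfrac45|E(H_i)|.$$
W.h.p. the process ends after $O(\ell)$ iterations. Each iteration puts a node in at most one cluster, which gives (2). Finally, $H_i$ contains all non-cluster edges between nodes of layers at least $i$, which gives (3). ∎
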